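\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}

\title{Connective constants of vertex-transitive graphs and the golden mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the connective constant of an infinite, connected, simple, cubic vertex-transitive graph is at least the golden mean, as conjectured by Grimmett and Li. In degree $d$ it is at least $d/2$, and at least $(1-o(1))d$ as $d\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

The connective constant $\mu(G)$ of a vertex-transitive graph $G$ is the exponential growth rate of its number of self-avoiding walks. If $G$ has degree $d$ then clearly $\mu(G)\le d-1$. Lower bounds are harder, because a walk may trap itself. Grimmett and Li \cite{GL15} proved that $\mu(G)\ge\sqrt{d-1}$ for infinite, connected, simple $G$, and asked for the best possible bound. For $d=3$ they proposed the golden mean $\phi=(1+\sqrt5)/2$, which is the connective constant of the ladder $\mathbb{Z}\times K_2$ \cite{AJ,GL15,GL20}.

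They verified this for several families of cubic graphs, among them Cayley graphs of groups with positive first Betti number and topologically locally finite planar graphs \cite{GL20}. Georgakopoulos and Wendland \cite{GW} settled the $2$-ended case using a Lipschitz harmonic function. To our knowledge, $\sqrt{d-1}$ has remained the best general bound. We prove the conjecture in full.

\begin{thm}\label{t:golden}
Every infinite, connected, simple, vertex-transitive graph $G$ of degree $3$ satisfies $\mu(G)\ge\phi$.
\end{thm}

The second theorem improves on $\sqrt{d-1}$ in all larger degrees and answers the general question asymptotically. We do not find the exact best constant for any fixed $d\ge4$.

\begin{thm}\label{t:large}
There is an absolute constant $C$ such that every infinite, connected, simple, vertex-transitive graph $G$ of degree $d$ satisfies
$$\mu(G)\ge\max\left\{\tfrac d2,\ d-Cd^{5/6}\log d\right\}.$$
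\end{thm}

One step towards the asymptotic bound resembles the idea with which Amir, Blachar, Gerasimova and Kozma \cite{ABGK} constructed Lipschitz harmonic functions on all infinite vertex-transitive graphs (it has precursors in \cite{ST,LP}). One takes a function given by the spectral theorem for the Laplacian and moves it around by automorphisms, so that a bound on its total energy becomes a Lipschitz bound at every vertex. We use the resulting map to show that a random spanning forest contains any typical long path with very small probability, so there must be many paths.

A random spanning tree can be sampled by contracting or deleting one edge at a time, with probabilities given by effective resistances. For Theorem~\ref{t:golden} we keep the contractions and deletions but use the fixed weights $\phi^{-1}$ and $\phi^{-2}$. That proof is purely combinatorial.

\section{Proof of Theorem \ref{t:golden}}

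We first fix some notation.

\begin{defn}
A walk is self-avoiding if its vertices are distinct. For a vertex-transitive graph $G=(V,E)$ with a fixed vertex $o$, let $c_n$ be the number of self-avoiding walks with $n$ edges starting at $o$. The connective constant is $\mu(G)=\lim c_n^{1/n}$, which exists by submultiplicativity. For a set $X$ of vertices, $\partial X$ is the set of edges with exactly one endpoint in $X$.
\end{defn}

In this section transitivity enters only through the next lemma. For finite graphs it is due to Mader \cite{Mader}, and the usual proof works for infinite ones.

\begin{lem}\label{l:mader}
Let $G$ be an infinite, connected, simple, vertex-transitive graph of degree $d$. Then $|\partial X|\ge d$ for every finite non-empty $X\subset V$.
\end{lem}

\begin{proof}
Let $\lambda\ge1$ be the minimum of $|\partial X|$ over such sets, and let $A$ be a smallest set attaining it. If $\gamma$ is an automorphism and $\gamma A$ meets $A$, then
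$$|\partial(A\cap\gamma A)|+|\partial(A\cup\gamma A)|\le|\partial A|+|\partial(\gamma A)|=2\lambda .$$
So $A\cap\gamma A$ also attains the minimum, and hence $\gamma A=A$. By transitivity, all vertices of $A$ therefore lie on the same number $j$ of edges of $\partial A$, where $1\le j\le d$. Since $G$ is simple, $|A|\ge d-j+1$. Thus $\lambda=j|A|\ge j(d-j+1)\ge d$.
\end{proof}

Put $x=1/\phi$, so that $x+x^2=1$ and $\frac12<x<1$. The theorem will follow from an inequality for finite graphs. For the induction to work, we must let the starting vertex have arbitrary degree.

\begin{defn}
A network is a finite multigraph without loops, with two distinguished vertices, the source $s$ and the sink $t$, in which all other vertices have degree $3$. These other vertices are called inner, and we write $I$ for the set of them. Let $k=\deg s$. The network is good if
\begin{itemize}
\item[(A)] $|\partial X|\ge3$ for every non-empty $X\subseteq I$, and
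\item[(B)] $|\partial(\{s\}\cup X)|\ge k$ for every $X\subseteq I$.
\end{itemize}
A path is a self-avoiding walk from $s$ to $t$, with parallel edges regarded as different. Its weight is $x^m$, where $m$ is its number of inner vertices. For an edge $e$ at $s$, let $Z(e)$ be the total weight of the paths whose first edge is $e$.
\end{defn}

To contract a set of vertices is to identify them and erase the resulting loops. Every edge boundary in the contracted graph is an edge boundary in the original one. In particular, contracting inner vertices into $t$ keeps a network good.

\begin{lem}\label{l:main}
In a good network, $Z(e)\ge1$ for every edge $e$ at $s$.
\end{lem}

\begin{proof}
We use induction on $|I|$. If $e$ ends at $t$ then $Z(e)=1$, which covers the case $I=\emptyset$. So let $e$ end at $u\in I$, and assume the lemma for all networks with fewer inner vertices. We begin with three reductions.

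\smallskip
\emph{Case 1: some $X\subseteq I$ has $|X|\ge2$ and $|\partial X|=3$.}
Let $f,g$ be distinct edges of $\partial X$, and let $w$ be the endpoint of $g$ in $X$. Form a new network by contracting the complement of $X$ to a source, erasing $g$, and declaring $w$ to be the sink. It inherits (A), and its source has degree $2$. For $Y\subseteq X\setminus\{w\}$, the edge boundary of $Y$ together with the source is $\partial(X\setminus Y)\setminus\{g\}$, which has at least $2$ elements. So the new network is good.

Apply the induction hypothesis to the edge $f$, and multiply by $x$ to account for $w$. We find that the self-avoiding ways to cross $X$ from $f$ to $g$ have total weight at least $x$, which is the weight of a single vertex. This holds for every choice of $f$ and $g$. Hence contracting $X$ to one inner vertex does not increase $Z(e)$. The contracted network is good and smaller, so $Z(e)\ge1$.

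\smallskip
\emph{Case 2: some $X$ with $\emptyset\ne X\subsetneq I$ has $|\partial(\{s\}\cup X)|=k$.}
Contract $I\setminus X$ into $t$ to get a network $N_1$. Separately, contract $X$ into $s$ to get a network $N_2$. Both sources have degree $k$, so both networks are good, and both are smaller. A path in $N_1$ with last edge $f$ and a path in $N_2$ with first edge $f$ combine to a path in the original network. The weights multiply, and different pairs give different paths. The induction hypothesis for $N_2$ and then for $N_1$ gives $Z(e)\ge1$.

\smallskip
\emph{Case 3: some $v\in I$ has at least two edges to $t$.}
Contract $v$ into $t$. A path in the smaller network whose last edge used to end at $v$ extends to $t$ in two ways, each of which costs a factor $x$. Since $2x>1$, the contraction does not increase $Z(e)$, and again $Z(e)\ge1$.

\smallskip
From now on none of these cases occurs. In particular,
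\begin{align}
|\partial X|&\ge4&&\text{for }X\subseteq I,\ |X|\ge2,\label{e:A}\\
|\partial(\{s\}\cup X)|&\ge k+1&&\text{for }\emptyset\ne X\subsetneq I.\label{e:B}
\end{align}
By (A) we have $|\partial I|\ge3$, and by (B) with $X=I$ at least half of the edges of $\partial I$ go to $t$. As Case 3 is excluded, there are two distinct vertices $v,w\in I$ adjacent to $t$. We name them so that $v\ne u$.

Let $a,b\ne t$ be the other two neighbours of $v$. They are distinct. Indeed, two edges between inner vertices would violate (A), and two edges from $s$ to one inner vertex would violate (B). Let $N^+$ be the network obtained by contracting $v$ into $t$. Let $N^-$ be obtained by removing $v$ and adding an edge $ab$. In both, $e$ is still an edge and the source has degree $k$. Write $Z^+(e)$ and $Z^-(e)$ for the corresponding sums.

The paths starting with $e$ fall into three classes: those avoiding $v$, those ending with the edge $vt$, and those using both $av$ and $vb$. Denote their total weights by $W_0$, $xW_1$ and $xW_2$. Then
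$$Z^+(e)=W_0+W_1,\qquad Z^-(e)=W_0+W_2,$$
and since $x\ge1-x$,
\begin{equation}\label{e:cd}
Z(e)=W_0+xW_1+xW_2\ge xZ^+(e)+(1-x)Z^-(e).
\end{equation}

We claim that $Z^+(e)\ge2x$. The vertex $u$ is inner in $N^+$, and $e$ is its only edge to $s$. Contract $u$ into $s$ in $N^+$. The new source has degree $k+1$. For $X\subseteq I\setminus\{u,v\}$, inequality \eqref{e:B} applies to $X\cup\{u\}$, so the new network is good. Apply the induction hypothesis to each of the two edges at $u$ other than $e$, and multiply by $x$ to account for $u$. This proves the claim.

Next we claim that $Z^-(e)\ge x$. For $S\subseteq\{s\}\cup(I\setminus\{v\})$, the size of the edge boundary of $S$ in $N^-$ is
$$\begin{cases}|\partial(S\cup\{v\})|-1&\text{if }a,b\in S,\\ |\partial S|&\text{otherwise,}\end{cases}$$
where $\partial$ refers to the original network. So by \eqref{e:A} the network $N^-$ satisfies (A). By \eqref{e:B} it satisfies (B) for every $X$, except possibly $X=I\setminus\{v\}$. This exceptional set contains $w$. Contracting $w$ into $t$ in $N^-$ therefore gives a good network, to which the induction hypothesis applies. Each of its paths is either a path in $N^-$ already, or becomes one when the edge $wt$ is appended, at the cost of a factor $x$. This proves the second claim.

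Substituting both claims in \eqref{e:cd},
\begin{equation*}
Z(e)\ge x\cdot2x+(1-x)\cdot x=x^2+x=1.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:golden}]
Fix $n\ge1$. Take $s=o$, and contract all vertices at distance more than $n$ from $o$ to a sink $t$. By Lemma~\ref{l:mader} this is a good network with $k=3$. A path with $m$ inner vertices has $m\ge n$, and it is a self-avoiding walk in $G$ with $m+1$ edges. Different paths give different walks. By Lemma~\ref{l:main},
$$\sum_{m\ge n}c_{m+1}x^m\ge3 .$$
Since this holds for every $n$, the series $\sum_m c_{m+1}x^m$ diverges. Hence $\mu(G)\ge1/x=\phi$.
\end{proof}

\section{Proof of Theorem \ref{t:large}}

Throughout this section $G=(V,E)$ is as in the theorem.

\begin{defn}
Let $\ell^2(E)$ be the space of antisymmetric square-summable functions on directed edges, with each edge counted once in the norm. Let $\chi_{uv}$ be the unit vector of the directed edge $(u,v)$. Put $\nabla f(u,v)=f(u)-f(v)$ and $\Delta=\nabla^*\nabla$. Let $\Pi$ be the orthogonal projection of $\ell^2(E)$ onto the closure of $\nabla\ell^2(V)$.
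\end{defn}

We use two facts about the wired uniform spanning forest $F$, a random subgraph of $G$ (see \cite{BLPS}). Almost surely every vertex lies in an infinite component of $F$. For distinct edges $e_1,\dots,e_n$, oriented arbitrarily, the transfer current theorem states that
\begin{equation}\label{e:tc}
\PP(e_1,\dots,e_n\in F)=\det\big(\langle\Pi\chi_{e_i},\Pi\chi_{e_j}\rangle\big)_{i,j\le n}.
\end{equation}
By the first fact,
\begin{equation}\label{e:one}
\sum_\pi\PP(\pi\subset F)\ge1,
\end{equation}
where $\pi$ runs over the self-avoiding walks with $n$ edges from $o$. So we need upper bounds for the determinants in \eqref{e:tc}.

The sum of the vectors $\chi_e$ around a cycle is orthogonal to all gradients. Hence there is a map $\Psi\colon V\to\ell^2(E)$ with $\Psi(u)-\Psi(v)=\Pi\chi_{uv}$ whenever $u\sim v$. The next lemma compares it with a map of much smaller Lipschitz constant. This is the step that resembles \cite{ABGK}. Inequality \eqref{e:foster} in the proof is a known form of Foster's theorem; compare \cite{BLPS}.

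\begin{lem}\label{l:lip}
There is a map $\Phi\colon V\to\ell^2(E)$ such that
\begin{align}
\sum_{u\sim v}\|\Phi(u)-\Phi(v)\|^2&\le\frac2d&&\text{for all }v\in V,\label{e:lip}\\
\|\Psi(u)-\Psi(v)\|^2&\le\frac2d+\|\Phi(u)-\Phi(v)\|^2&&\text{for all }u,v\in V.\label{e:comp}
\end{align}
\end{lem}

\begin{proof}
For $\varepsilon>0$ let $f_v=(\Delta+\varepsilon)^{-1/2}\delta_v$. By the spectral theorem $\|\nabla f_v\|^2=\langle\Delta f_v,f_v\rangle\le1$. The functions $f_v$ are the images of $f_o$ under automorphisms, so they all have the same norm. Also $\sum_{u\sim v}(f_v-f_u)=\Delta f_v$. Therefore
$$\sum_{u\sim v}\|f_u-f_v\|^2=2\sum_{u\sim v}\langle f_v-f_u,f_v\rangle=2\|\nabla f_v\|^2\le2 .$$
For $u\sim v$ we have $\|f_u-f_v\|^2=\langle\nabla(\Delta+\varepsilon)^{-1}\nabla^*\chi_{uv},\chi_{uv}\rangle$. As $\varepsilon\to0$, the operator $\nabla(\Delta+\varepsilon)^{-1}\nabla^*=\nabla\nabla^*(\nabla\nabla^*+\varepsilon)^{-1}$ converges strongly to $\Pi$. We conclude that
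\begin{equation}\label{e:foster}
\sum_{u\sim v}\|\Psi(u)-\Psi(v)\|^2\le2 .
\end{equation}

Now put $\Phi(v)=\Psi(v)-\frac1d\nabla\delta_v$. Summing along a walk from $u$ to $v$ shows that $\langle\Psi(u)-\Psi(v),\nabla f\rangle=f(u)-f(v)$ for every $f\in\ell^2(V)$. Since $G$ is simple, $\|\nabla\delta_u-\nabla\delta_v\|^2=2d+2\cdot\mathbf 1_{u\sim v}$ for $u\ne v$. Expanding the square, we get for $u\ne v$
$$\|\Phi(u)-\Phi(v)\|^2=\|\Psi(u)-\Psi(v)\|^2-\frac2d+\frac2{d^2}\mathbf 1_{u\sim v}.$$
This gives \eqref{e:comp}. Summing over $u\sim v$ and using \eqref{e:foster} gives \eqref{e:lip}.
\end{proof}

\begin{lem}\label{l:det}
Let $\pi=(v_0,\dots,v_j)$ be a self-avoiding walk with $j\ge1$, and let $R=\max_{i,l}\|\Psi(v_i)-\Psi(v_l)\|^2$. Then $\PP(\pi\subset F)\le(j+1)(R/2)^j$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the Gram matrix of the $j+1$ vectors obtained from $\Psi(v_0),\dots,\Psi(v_j)$ by subtracting their mean. Then
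$$\tr\Gamma=\frac1{j+1}\sum_{i<l}\|\Psi(v_i)-\Psi(v_l)\|^2\le\frac{jR}2 .$$
Let $D$ be the $j\times(j+1)$ matrix that takes consecutive differences. Then $\det(DD^T)=j+1$, and $D=(DD^T)^{1/2}U$ where $U$ has orthonormal rows. By \eqref{e:tc} and the inequality of arithmetic and geometric means,
\begin{equation*}
\PP(\pi\subset F)=\det(D\Gamma D^T)=(j+1)\det(U\Gamma U^T)\le(j+1)\Big(\frac{\tr\Gamma}{j}\Big)^j.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:large}]
We start with the asymptotic bound. By enlarging $C$ we may assume that $d\ge1000$. Let $m=\lfloor(d/1000)^{1/6}\rfloor$. Call an edge $uv$ steep if $\|\Phi(u)-\Phi(v)\|^2>2/(dm^3)$. By \eqref{e:lip}, each vertex lies on at most $m^3$ steep edges.

By \eqref{e:tc} and Lemma~\ref{l:lip}, any single edge belongs to $F$ with probability at most $4/d$. If a self-avoiding walk has $j\le m$ edges and none is steep, then \eqref{e:comp} and the triangle inequality give $R\le\frac2d(1+\frac1m)$ in Lemma~\ref{l:det}. So such a walk lies in $F$ with probability at most $3(m+1)d^{-j}\le6md^{-j}$.

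Let $\pi$ be a self-avoiding walk with $n$ edges, of which $b$ are steep. Cut it into its $b$ steep edges and at most $n/m+b+1$ pieces, each having at most $m$ edges and no steep edge. The determinant of a positive semidefinite matrix is at most the product of the determinants of its diagonal blocks. Hence
\begin{equation}\label{e:path}
\PP(\pi\subset F)\le4^b(6m)^{n/m+b+1}d^{-n}\le6m\,(12m)^{2\max\{b,\,n/m\}}d^{-n}.
\end{equation}
For $b\ge n/m$, the number of walks from $o$ with $n$ edges, exactly $b$ of them steep, is at most
$$\binom nb m^{3b}d^{n-b}\le\Big(\frac{3m^4}{d}\Big)^bd^n .$$
So the walks with at least $n/m$ steep edges contribute at most
$$6m\sum_{b\ge n/m}\Big(\frac{432m^6}{d}\Big)^b\le6m\sum_{b\ge n/m}2^{-b}$$
to \eqref{e:one}. For large $n$ this is less than $\frac12$. Applying \eqref{e:path} to the remaining walks gives $c_n\cdot6m(12m)^{2n/m}d^{-n}\ge\frac12$. Therefore
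$$\mu(G)\ge d\,(12m)^{-2/m}\ge d-\frac{2d\log(12m)}m\ge d-Cd^{5/6}\log d .$$

For the bound $d/2$ we weight the edges so that none is too likely, using the maximum entropy method of Asadpour, Goemans, M\k{a}dry, Oveis Gharan and Saberi \cite{AGMOS}. Fix $n$ and contract all vertices at distance more than $n$ from $o$ to one vertex $t$. Call the resulting finite graph $H$, and let $N$ be its number of vertices. By Lemma~\ref{l:mader}, every non-empty proper set of vertices of $H$ has at least $d$ boundary edges. For $y\in[0,\infty)^{E(H)}$ write $y(T)=\sum_{e\in T}y_e$ and
$$h(y)=\log\sum_T\exp(-y(T))+\frac2d\sum_ey_e,$$
where $T$ runs over the spanning trees of $H$.

For $\tau\ge0$, let $\kappa(\tau)$ be the number of components of the spanning subgraph formed by the edges with $y_e\le\tau$. If $\kappa(\tau)\ge2$, then at least $d\kappa(\tau)/2$ edges have $y_e>\tau$. Also $\kappa(\tau)-1\le(1-1/N)\kappa(\tau)$. So the greedy algorithm gives
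$$\min_Ty(T)=\int_0^\infty(\kappa(\tau)-1)\,d\tau\le\Big(1-\frac1N\Big)\frac2d\sum_ey_e .$$
It follows that $h(y)\ge\frac2{dN}\sum_ey_e$, and hence $h$ attains its minimum at some $y$.

Choose a spanning tree $T$ with probability proportional to $\exp(-y(T))$. At the minimum,
$$0\le\frac{\partial h}{\partial y_e}=\frac2d-\PP(e\in T)\qquad\text{for every edge }e.$$
By the transfer current theorem for finite weighted graphs \cite{BP,BLPS}, the probabilities $\PP(e_1,\dots,e_n\in T)$ are the principal minors of a positive semidefinite matrix. By Hadamard's inequality, $T$ therefore contains any given $n$ distinct edges with probability at most $(2/d)^n$. The first $n$ edges on the way from $o$ to $t$ in $T$ always form a self-avoiding walk in $G$. Thus $c_n(2/d)^n\ge1$, and $\mu(G)\ge d/2$.
\end{proof}

\end{document}
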